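\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\allowdisplaybreaks
\swapnumbers
\theoremstyle{plain}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cC}{\mathcal C}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\sgn}{sgn}

\title[On the Muckenhoupt--Wheeden inequality]{On the operators that satisfy the Muckenhoupt--Wheeden inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

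\begin{document}

\begin{abstract}
Let $T$ be a Haar multiplier or a Calder\'on--Zygmund operator. We find all Young functions $\Phi$ for which $T$ maps $L^1(M_\Phi w)$ to $L^{1,\infty}(w)$ for every weight $w$. They are exactly those for which $T$ maps $L^p((M_\Phi w/w)^pw)$ to $L^p(w)$, and each operator has its own smallest one. For Haar multipliers that depend only on the scale, and for a class of Fourier multipliers, this smallest function is given by a chaining functional of the symbol. Every growth rate $t(\log\log t)^\beta$, $0\le\beta\le1$, occurs. In particular, the Muckenhoupt--Wheeden conjecture is true for some convolution operators with non-integrable kernels.
\end{abstract}

\maketitle

\section{Introduction}

In 1971 Fefferman and Stein \cite{FS} showed that the maximal operator $M$ maps $L^1(Mw)$ to $L^{1,\infty}(w)$ for every weight $w$. Muckenhoupt and Wheeden asked whether a singular integral $T$ has the same property. To state this question together with its weaker forms, let $\Phi$ be a Young function, that is, convex and nondecreasing on $[0,\infty)$ with $\Phi(0)=0$ and $\Phi(1)=1$. Write $\av f_Q$ for the average of $f$ over a cube $Q$, and put
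\[
M_\Phi w(x)=\sup_{Q\ni x}\ \inf\{a>0:\av{\Phi(w/a)}_Q\le1\}.
\]
We consider the inequalities
\begin{align}
\sup_{\lambda>0}\lambda\, w(\{|Tf|>\lambda\})&\le C\int|f|\,M_\Phi w,\label{e.W}\\
\int|Tf|^pw&\le C\int|f|^p\Bigl(\frac{M_\Phi w}{w}\Bigr)^pw.\label{e.S}
\end{align}
Both are required for all weights $w$ and all bounded, compactly supported $f$, with $C$ independent of $f$ and $w$. In \eqref{e.S}, $f$ vanishes where $w$ does. When $T$ is a Haar multiplier, all cubes are dyadic.

The Muckenhoupt--Wheeden conjecture is \eqref{e.W} with $\Phi(t)=t$. For this $\Phi$, Cruz-Uribe and P\'erez \cite{CP} proved that \eqref{e.W} implies \eqref{e.S}. Reguera \cite{R} disproved the dyadic conjecture by constructing a Haar multiplier and a weight for which \eqref{e.S} fails with $p=2$.

For the class of all Calder\'on--Zygmund operators the threshold in \eqref{e.W} is now known. Rivera-R\'{\i}os \cite{RR} proved \eqref{e.W} for $\Phi(t)\approx t\log\log t$. Caldarelli, Lerner and Ombrosi \cite{CLO} had shown that it fails for the Hilbert transform when $\Phi(t)=o(t\log\log t)$. These results describe the worst operators. Here we determine the threshold of each individual operator, in both inequalities.

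\begin{definition}\label{d.Gamma}
For $t\ge1$ let
\[
\Gamma_T(t)=1+\sup\frac1{w(Q)}\int_Q|T^*w|\,\frac{w}{Mw}.
\]
The supremum is over all cubes $Q$ and all weights $w\not\equiv0$ supported in $Q$ with $w\le t\av w_Q$. For $t<1$ put $\Gamma_T(t)=\Gamma_T(1)$.
\end{definition}

\begin{theorem}\label{t.main}
Let $T$ be a Haar multiplier or a Calder\'on--Zygmund operator on $\R^d$, and let $\Phi$ be a Young function. The following are equivalent.
\begin{enumerate}
\item[(a)] The weak type inequality \eqref{e.W} holds.
\item[(b)] Inequality \eqref{e.S} holds for some $1<p<\infty$.
\item[(c)] Inequality \eqref{e.S} holds for all $1<p<\infty$.
\item[(d)] There is $c>0$ such that $\Phi(t)\ge c\,t\,\Gamma_T(t)$ for all $t\ge1$.
\end{enumerate}
\end{theorem}

We will see that $\Gamma_T$ is doubling. Hence $t\,\Gamma_T(t)$ is comparable to a Young function, which we call the \emph{optimal bump} of $T$. For $\Phi(t)=t$, the theorem says that Reguera's $L^2$ inequality is equivalent to the conjecture, operator by operator.

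Next we compute $\Gamma_T$ for two families of operators. Let $\E_j$ denote averaging over the dyadic cubes of side $2^{-j}$. Let $A$ be an interval of integers.
\begin{enumerate}
\item[(H)] $T=\sum_{j\in\Z}m_j(\E_{j+1}-\E_j)$ with real $|m_j|\le1$. Here $\omega(A)$ is the diameter of $\{m_j:j\in A\}$.
\item[(F)] $\widehat{Tf}=m\hat f$ with $|m|\le1$ and $m(-\xi)=\overline{m(\xi)}$. Here $\omega(A)$ is the diameter of $\{m(\xi):2^j\le|\xi|<2^{j+1},\ j\in A\}$. We assume that for some integer $K\ge1$,
\begin{equation}\label{e.reg}
|\xi|^{|\beta|}|\partial^\beta m(\xi)|\le K\,\omega([j-K,j+K])
\end{equation}
whenever $2^j\le|\xi|<2^{j+1}$ and $1\le|\beta|\le d+2$.
\end{enumerate}
Condition \eqref{e.reg} holds, for example, for all smooth homogeneous multipliers of degree zero.

\begin{definition}\label{d.gamma}
For an integer $L\ge0$ let
\[
\gamma_L=\inf_{\cC_0,\dots,\cC_L}\ \sup_{j\in\Z}\ \sum_{i=0}^L2^i\,\omega(A_i(j)).
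\]
The infimum is over sets $\cC_i\subset\Z$ with at most $2^{2^i}$ points. The set $A_i(j)$ is the largest interval that contains $j$ and misses $\cC_i$. If $j\in\cC_i$, it is empty and $\omega(A_i(j))=0$. Let $L(t)$ be the least $L\ge0$ with $t\le2^{2^{2^L}}$.
\end{definition}

This is a truncated version of Talagrand's functional $\gamma_1$ \cite{T}, placed on the set of scales.

\begin{theorem}\label{t.formula}
If $T$ is of type {\rm(H)} or {\rm(F)}, then
\[
\Gamma_T(t)\approx1+\gamma_{L(t)},\qquad t\ge1.
\]
In particular, the Muckenhoupt--Wheeden conjecture holds for $T$ if and only if $\sup_L\gamma_L<\infty$. Moreover, if $\Phi$ violates {\rm(d)}, there is a single weight $w$ such that $T$ is unbounded from $L^p((M_\Phi w/w)^pw)$ to $L^p(w)$ for every $1<p<\infty$.
\end{theorem}

\begin{corollary}\label{c.ex}
Let $\alpha\ge0$. Let $T$ be the Haar multiplier or the Fourier multiplier on $\R$ given by
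\[
m_j=\frac{(-1)^j}{\log^\alpha(e+|j|)},\qquad m(\xi)=\frac{-i\sgn\xi}{\bigl(\log\log(e^e+\xi^2+\xi^{-2})\bigr)^\alpha}.
\]
The optimal bump of $T$ is $t\,(\log\log(e^e+t))^{\max(1-\alpha,0)}$. Thus the Muckenhoupt--Wheeden conjecture is true for $T$ exactly when $\alpha\ge1$.
\end{corollary}

The case $\alpha=0$ contains Reguera's theorem and the two results on the Hilbert transform quoted above. None of these Fourier multipliers comes from a finite measure, since $m$ is odd and $\int_1^\infty m(\xi)\,d\xi/\xi$ diverges.

We now recall the earlier work and what we take from it. Reguera's example was carried over to the Hilbert transform by Reguera and Thiele \cite{RT}, to all $p$ by Reguera and Scurry \cite{RS}, and to classical singular integrals in $\R^d$ by Criado and Soria \cite{CS}. On the positive side, \cite{RR} was preceded by the bumps $L(\log L)^\epsilon$ of P\'erez \cite{P} and $L(\log\log L)^{1+\epsilon}$ of Domingo-Salazar, Lacey and Rey \cite{DLR}. It is observed in \cite{CLO} that the extrapolation of \cite{CP} has no evident extension to $M_\Phi$. Theorem \ref{t.main} gives this implication together with its converse.

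Our weights follow Reguera's principle: reverse the John--Nirenberg inequality on a small set, and start again with the remaining mass. Counting the crossings of a supermartingale to reach an Orlicz endpoint is an idea of \cite{RR}, where it is applied to a different process. The truncations in Section \ref{s.corona} are Lerner's \cite{L}. The passage from packings to partitions is modeled on the majorizing measure theorem \cite{T}. The use of rapidly oscillating patterns to make a convolution act like a martingale transform goes back to Bourgain \cite{B}.

Two limitations should be stated. For a general $T$, the function $\Gamma_T$ is a testing quantity, and we have no closed formula for it. For Fourier multipliers, our upper bound in Theorem \ref{t.formula} needs \eqref{e.reg}, while the lower bound uses only Mikhlin's conditions.

Section \ref{s.basic} fixes the notation. Section \ref{s.corona} contains the corona decomposition and the upper bounds, and Section \ref{s.constr} constructs the weights. The theorems are proved in Section \ref{s.proof}. One lemma needed for the construction is left to Section \ref{s.move}.

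\section{Basic concepts}\label{s.basic}

Operators are real, and weights are nonnegative and locally integrable. Cubes have sides parallel to the axes, $\ell(Q)$ is the side length, and $3Q$ is the concentric triple. A dyadic cube has \emph{scale} $j(Q)=j$ if $\ell(Q)=2^{-j}$. Constants $C,c$ may depend on $d$, $p$, $K$ and the kernel constants of $T$. We write $\Gamma=\Gamma_T$ and $U=T^*$.

\begin{definition}
A \emph{Haar multiplier} is an operator $T=\sum_Q\epsilon_Q1_Q(\E_{j(Q)+1}-\E_{j(Q)})$, with $Q$ dyadic and $|\epsilon_Q|\le1$. A \emph{Calder\'on--Zygmund operator} has norm at most $1$ on $L^2$, and is given off the support by a kernel with the standard size and H\"older estimates in both variables.
\end{definition}

Operators of type (F) are Calder\'on--Zygmund operators, since $\omega\le2$ and \eqref{e.reg} gives Mikhlin's conditions up to order $d+2$.

\begin{remark}
Sections \ref{s.basic}, \ref{s.corona} and \ref{s.proof} are written for Calder\'on--Zygmund operators. For Haar multipliers, read ``cube'' as ``dyadic cube'' and every dilate of $Q$ as $Q$ itself. Also work in one of the $2^d$ quadrants, which do not interact. With this reading the same proofs apply.
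\end{remark}

We use the following standard facts for $T$ and for $U$. See \cite{S}, \cite[Lemma 3.2]{L} and, for Haar multipliers, \cite{Bu}.
\begin{enumerate}
\item[(F1)] $T$ is of weak type $(1,1)$ and is bounded on $L^p$, $1<p<\infty$.
\item[(F2)] If $b$ is supported in $Q$ and has mean zero, then $\int_{(3Q)^c}|Tb|\,w\le C\|b\|_1\inf_QMw$.
\item[(F3)] The oscillation of $T(f1_{(3Q)^c})$ on $Q$ is at most $C\sup_{P\supseteq3Q}\av{|f|}_P$.
\item[(F4)] The operator $f\mapsto\sup_{Q\ni x}\|T(f1_{(3Q)^c})\|_{L^\infty(Q)}$ is of weak type $(1,1)$.
\end{enumerate}

We also use two facts about cubes. First, every cube $P$ is covered by at most $2^d$ dyadic cubes $Q$ with $\ell(P)\le\ell(Q)<2\ell(P)$ and $P\subset3Q$. Second, there are $3^d$ dyadic lattices such that every cube lies in a cube of comparable size from one of them \cite{LN}.

\begin{definition}
Let
\[
\|w\|_Q=\inf\{a>0:\av{|w|\,\Gamma(|w|/a)}_Q\le a\},\qquad M_Tw(x)=\sup_{Q\ni x}\|w\|_Q.
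\]
For a dyadic cube $Q$, let $\bar w(Q)$ be the supremum of $\av w_{3Q'}$ over dyadic $Q'\supseteq Q$.
\end{definition}

The quantity $\|w\|_Q$ is homogeneous and monotone in $|w|$. It satisfies $\|w\|_Q\ge\av{|w|}_Q$, and $\|w\|_P\le(|P'|/|P|)\|w\|_{P'}$ for $P\subseteq P'$.

\section{The Corona Decomposition}\label{s.corona}

In this section $w\not\equiv0$ is a bounded weight with compact support, and $\rho=2^d$.

\begin{definition}
The \emph{stopping cubes of level} $\nu\in\Z$ are the maximal dyadic cubes $R$ with $\av w_{3R}>\rho^\nu$. They form a collection $\cL_\nu$, and for them we put $\lambda_R=\rho^\nu$. The \emph{corona} $\cD(R)$ consists of the dyadic $Q\subseteq R$ that are not strictly contained in a cube of $\cL_{\nu+1}$.
\end{definition}

Maximality and the weak type of $M$ give
\begin{gather}
\lambda_R<\av w_{3R}\le\rho\lambda_R,\qquad \av w_P\le C\lambda_R\ \text{ for all cubes }P\supseteq Q\in\cD(R),\label{e.stop}\\
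\sum_{R\ni x}\lambda_R\le2Mw(x),\qquad\sum_{R\in\cL_\nu}\lambda_R|R|\le C\int w.\label{e.pack}
\end{gather}
For dyadic $Q\subseteq P$ write $[P,Q]=\|U(w1_{3P\setminus3Q})\|_{L^\infty(Q)}$. For $P\in\cD(R)$ and $e\in\Z\cup\{\infty\}$ let
\[
F_{P,e}(x)=\sup\{[P,Q]:x\in Q\subseteq P,\ Q\in\cD(R),\ j(Q)\le e\},\qquad F_R=F_{R,\infty}.
\]
These functions are zero outside $P$ and $R$, respectively.

Every $x$ lies in a stopping cube $R_0$ such that $3R_0$ contains the support of $w$. For almost every $x$ and any such $R_0$,
\begin{equation}\label{e.point}
|Uw(x)|\le\sum_{x\in R\subseteq R_0}F_R(x)+Cw(x).
\end{equation}
To see this, telescope along the stopping cubes containing $x$. Let $R$ be the last of them. For small dyadic $Q\ni x$, (F1) gives $|U(w1_{3R})|\le[R,Q]+C\av w_{3Q}$ on half of $Q$. At Lebesgue points this yields $|U(w1_{3R})(x)|\le F_R(x)+Cw(x)$.

Suppose that $w$ is supported in a cube $Q$ and $\av w_Q=1$. For $x\in Q$ we may take $R_0\in\cL_{-3}$, because $\rho^{-3}<6^{-d}$. So for every $\Theta\ge1$,
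\begin{equation}\label{e.test}
\int_Q|Uw|\frac w{Mw}\le C\Theta\,w(Q)+\sum_{\nu\ge-3}\sum_{R\in\cL_\nu}\int(F_R-\Theta\lambda_R)_+.
\end{equation}
If $w\le t$, at most $4+\log_\rho t$ levels occur in this sum.

\begin{definition}
A number $\delta>0$ is \emph{admissible} for an interval $A$ of scales if the following holds for all bounded $f$, all $s>0$ and all dyadic $P$ with $j(P)\in A$. The dyadic cubes $Q\subseteq P$ with $j(Q)\in A$ and $\|U(f1_{3P\setminus3Q})\|_{L^\infty(Q)}>s$ cover a set of measure at most $\delta s^{-1}\int_{3P}|f|$.
\end{definition}

By (F4), some constant is admissible for $\Z$.

\begin{lemma}[John--Nirenberg]\label{l.JN}
Let $P\in\cD(R)$, let $\delta$ be admissible for $[j(P),e]$, and let $F=F_{P,e}$. Then $|\{F>\delta\lambda_R\}|\le w(3P)/\lambda_R$. Also, for $s,s'\ge0$,
\[
\int(F-(s+s')\lambda_R)_+\le C\delta\lambda_R\exp(-cs'/\delta)\,|\{F>s\lambda_R\}|.
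\]
\end{lemma}

\begin{proof}
The first claim is the definition. The set $\{F>s\lambda_R\}$ is the union of the maximal cubes $Q\in\cD(R)$, $Q\subsetneq P$, with $j(Q)\le e$ and $[P,Q]>s\lambda_R$. Let $Q'$ be the parent of such a $Q$. Admissibility in $Q'$ gives $[Q',Q]\le\delta w(3Q')/|Q|\le C\delta\lambda_R$. Hence $[P,Q]\le(s+C\delta)\lambda_R$.

Admissibility in $Q$ now shows that $F\le(s+C'\delta)\lambda_R$ on at least half of $Q$. So raising $s$ by $C'\delta$ at least halves $|\{F>s\lambda_R\}|$. Iterate and integrate.
\end{proof}

The next lemma is where the definition of $\Gamma$ enters. We add mass on the sets where $F_R$ is large, and test on the resulting weight.

\begin{lemma}[Block Lemma]\label{l.block}
There are constants $\Lambda,C_1\ge1$ with the following property. If $h\ge1$ and $\kappa\ge\Gamma(C_1\rho^h)$, then for any $h$ consecutive levels,
\[
\sum_R\lambda_R\,|\{F_R>\Lambda\kappa\lambda_R\}|\le C\int w,
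\]
where $R$ runs over the stopping cubes of these levels.
\end{lemma}

\begin{proof}
Only stopping cubes of the given levels are considered. Let $\nu_1$ be the highest of these levels, and put
\[
G_R=\{F_R>\Lambda\kappa\lambda_R\},\qquad X(R)=\sum_{R'\subseteq R}\lambda_{R'}|G_{R'}|.
\]
By \eqref{e.pack} it suffices to prove $X(R)\le\lambda_R|R|$. We use downward induction on the level. Fix $R$ and assume the bound for all stopping cubes strictly inside $R$. No constant below depends on $\Lambda$. Let
\[
v=\sum_{R'\subseteq R}\lambda_{R'}\Bigl(1_{G_{R'}}+\frac{|G_{R'}|}{|R'|}1_{R'}\Bigr)\le4\rho^{\nu_1}.
\]

Let $Q\subseteq R$ be dyadic, and let $R''$ be the smallest of our stopping cubes containing it. The terms with $R'\supseteq Q$ add up to at most $4\lambda_{R''}$. By the induction hypothesis, the other terms have integral at most $2\rho\lambda_{R''}|Q|$ over $Q$. Thus $\av v_Q\le C\lambda_{R''}\le C\bar w(Q)$. In particular $\int v\le C\lambda_R|R|$, so $\av v_Q\le C\bar w(Q)$ for the dyadic cubes containing $R$ as well. It follows that $Mv\le CMw$.

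For $Q\in\cD(R')$, (F1) and \eqref{e.stop} give a set $H_Q\subseteq Q$ with $|H_Q|\ge|Q|/2$ and
\begin{equation}\label{e.HQ}
|U(w1_{3Q})|+Mw\le C_2\lambda_{R'}\quad\text{on }H_Q.
\end{equation}
Let $w1_{3R}=g+b$ be the Calder\'on--Zygmund decomposition at height $C_3\rho^{\nu_1}$, with cubes $Q_i$. Put $\Omega=\bigcup3Q_i$. If $C_3$ is large, the $Q_i$ lie in $3R$ and $\Omega$ misses all the sets $H_Q$. Off $\Omega$ we have $Mg\le CMw$.

The weights $W_1=g+v$ and $W_2=2g+v$ are supported in $3R$. Their averages over $3R$ are comparable to $\lambda_R$, and they are bounded by $C\rho^{\nu_1}$. For a suitable $C_1$, Definition \ref{d.Gamma} therefore gives
\[
\int|UW_k|\frac{W_k}{MW_k}\le C\kappa\lambda_R|R|,\qquad k=1,2.
\]
Now $Ug=UW_2-UW_1$, and $W_k/MW_k\ge cv/Mw$ off $\Omega$. Since $v\le CMw$, the function $b$ is handled by (F2) for Lebesgue measure. We obtain
\begin{equation}\label{e.upper}
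\int_{\Omega^c}|U(w1_{3R})|\frac v{Mw}\le C\kappa\lambda_R|R|.
\end{equation}

It remains to bound the left side from below. Fix $R'$. By (F3) and \eqref{e.HQ}, for $Q\in\cD(R')$,
\[
|U(w1_{3R})|\ge[R,Q]-C\lambda_{R'}\quad\text{on }H_Q.
\]
The set $G_{R'}$ is a disjoint union of cubes $Q\in\cD(R')$ with
\[
[R,Q]+[R,R']\ge[R',Q]>\Lambda\kappa\lambda_{R'}.
\]
So for large $\Lambda$ we have $|U(w1_{3R})|\ge\Lambda\kappa\lambda_{R'}/4$ either on $H_{R'}$ or on all of these $H_Q$. In both cases the term of $v$ belonging to $R'$ contributes at least $\Lambda\kappa\lambda_{R'}|G_{R'}|/(8C_2)$ to \eqref{e.upper}. Hence $\Lambda X(R)\le C\lambda_R|R|$, and a large $\Lambda$ closes the induction.
\end{proof}

\begin{lemma}\label{l.mod}
We have $\Gamma(t)\le1+\sqrt t$ for $t\ge1$. For all $s,t\ge0$,
\[
\Gamma(st)\le C\max(\Gamma(s),\Gamma(t)).
\]
\end{lemma}

\begin{proof}
The first bound follows from $\int_Q|Uw|\le|Q|^{1/2}\|w\|_2$. For the second, it is enough to show $\Gamma(t^2)\le C\Gamma(t)$ for large $t$. Let $h$ be the largest integer with $C_1\rho^h\le t$. If $w\le t^2$, three blocks of $h$ levels cover the sum in \eqref{e.test}. Take $\Theta=\Lambda\Gamma(t)$ and apply Lemmas \ref{l.JN} and \ref{l.block}.
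\end{proof}

In particular $\Gamma$ is doubling. We can now remove the restriction on the number of levels.

\begin{proposition}\label{p.K}
For every bounded function $u$ with compact support,
\[
\int(|Uu|-CM_Tu)_+\le C\int|u|.
\]
\end{proposition}

\begin{proof}
Splitting $u$ into positive and negative parts, we may assume $u=w\ge0$. For a stopping cube $R$, define the integer $k(R)$ and the number $\kappa_R$ by
\[
2^{k(R)}\le\sup_{P\supseteq3R}\|w\|_P<2^{k(R)+1},\qquad\kappa_R=2^{k(R)}/\lambda_R.
\]
Then $\kappa_R\in\{1,2,4,\dots\}$, we have $2^{k(R)}\le M_Tw$ on $R$, and $k(R)$ is nondecreasing as $R$ shrinks.

Let $n$ be a large constant, to be fixed below. Call $R$ \emph{late} if the stopping cube $n$ levels above it has the same value of $k$. Otherwise call it \emph{early}. We shall prove that for each $\kappa$,
\begin{align}
\sum_{R:\,\kappa_R=\kappa}\lambda_R\,|\{F_R>C\kappa\lambda_R\}|&\le C\int w,\label{e.early}\\
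\sum_{R\text{ late}:\,\kappa_R=\kappa}\lambda_R|R|&\le C\int w.\label{e.late}
\end{align}

Assume these for the moment. Put $\theta_R=(C+1)\kappa_R\lambda_R$ for early cubes, with $C$ as in \eqref{e.early}, and $\theta_R=\kappa_R^{1/2}\lambda_R$ for late cubes. By Lemma \ref{l.JN},
\[
\sum_R\int(F_R-\theta_R)_+\le C\sum_{\kappa}\bigl(e^{-c\kappa}+e^{-c\sqrt\kappa}\bigr)\int w\le C\int w.
\]
A point $x$ lies in at most $n$ early cubes with a given value of $k$. For a late cube containing $x$ we have $\theta_R\le(\lambda_RM_Tw(x))^{1/2}$. Hence $\sum_{R\ni x}\theta_R\le CM_Tw(x)$, and \eqref{e.point} proves the proposition.

\smallskip
\emph{Proof of \eqref{e.early}.} Let $C_4$ be large, and let $h\ge1$ be the largest integer with $\Gamma(\rho^h)\le C_4\kappa$. If there is no largest one, Lemma \ref{l.block} applies to arbitrarily long blocks and we are done. Otherwise divide the levels into blocks $[\nu_0,\nu_0+h)$.

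Fix a block. Let $V$ be the union of the cubes $3R$, where $R$ is in the block and $\kappa_R=\kappa$. These $R$ are also stopping cubes of $w1_V$, with the same levels, coronas and functions $F_R$. Since $\Gamma(C_1\rho^h)\le C\kappa$, Lemma \ref{l.block} bounds the contribution of the block by $Cw(V)$.

For such an $R$ put $a=2\kappa\lambda_R$, so that $\av{w\Gamma(w/a)}_{3R}\le a$. Where $w>\rho^{h+1}\lambda_R$, Lemma \ref{l.mod} gives
\[
C_4\kappa<\Gamma(w/\lambda_R)\le C\max(\Gamma(w/a),3\kappa).
\]
Thus $\Gamma(w/a)>cC_4\kappa$ there. For large $C_4$, this part of $3R$ carries at most a quarter of $w(3R)$. The same is true of the part where $w<\lambda_R/4$. So at least half of $w(3R)$ lies in
\[
H=\{\rho^{\nu_0}/4\le w\le\rho^{\nu_0+2h}\}.
\]
By Vitali's lemma, choose disjoint cubes $3R_i$ from our family with $V\subseteq\bigcup15R_i$. By \eqref{e.stop}, $w(15R_i)\le Cw(3R_i)$. Hence $w(V)\le Cw(H)$. The sets $H$ of the different blocks have bounded overlap, which proves \eqref{e.early}.

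\smallskip
\emph{Proof of \eqref{e.late}.} Let $R\in\cL_\nu$ be late with $\kappa_R=\kappa$, and let $R^+\in\cL_{\nu-n}$ contain it. Since $k(R^+)=k(R)$, one of the $3^d$ lattices has a cube $P^+\supseteq3R^+$ with
\[
\|w\|_{P^+}\ge c\kappa\rho^\nu,\qquad\av w_P\le C\rho^{\nu-n}\quad\text{for all }P\supseteq P^+.
\]
By pigeonholing, the same lattice has a cube $P^-\subseteq P^+$ that meets $3R$, has side comparable to $\ell(R)$, and satisfies
\[
\av w_{P^-}\ge c\rho^\nu,\qquad\|w\|_P\le C\kappa\rho^\nu\quad\text{for all }P\supseteq P^-.
\]
It suffices to treat the cubes $R$ assigned to one lattice.

For $P$ in this lattice with $w(P)>0$, let $w^*_P$ be the supremum of the averages of $w$ over the lattice cubes containing $P$. Put
\[
Y_P=\frac1{w(P)}\int_P\Gamma(w/w^*_P)\,w.
\]
Since $w_P^*$ is nondecreasing as $P$ shrinks, $Y$ is a nonnegative supermartingale for the measure $w\,dx$.

We have $w^*_{P^+}\le C\kappa\rho^\nu$. As $\Gamma$ is doubling, $\av{w\Gamma(w/w^*_{P^+})}_{P^+}\ge c\kappa\rho^\nu$, and so $Y_{P^+}\ge c\rho^n\kappa$. On the other hand $w^*_{P^-}\ge c\rho^\nu$, so Lemma \ref{l.mod} gives
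\[
\Gamma(w/w^*_{P^-})\le C\,\Gamma\bigl(w/(C\kappa\rho^\nu)\bigr)+C\kappa.
\]
Therefore $Y_{P^-}\le C_5\kappa$. We now fix $n$ so that $Y_{P^+}\ge2C_5\kappa$. Then $Y$ makes a downcrossing of $[C_5\kappa,2C_5\kappa]$ between $P^+$ and $P^-$.

Let $Z_\nu$ be the union of the cubes $P^-$ coming from level $\nu$. Suppose $x\in Z_\nu\cap Z_{\nu'}$ with $\nu'\ge\nu+C$. The bounds on $\|w\|_P$ show that the cube $P^+\ni x$ of level $\nu'$ cannot contain the cube $P^-\ni x$ of level $\nu$. So it lies strictly inside, and the two downcrossings are distinct.

By Doob's upcrossing inequality, a nonnegative supermartingale makes on average at most two downcrossings of an interval $[y,2y]$. Hence $\sum_\nu w(Z_\nu)\le C\int w$. Finally, the cubes $R$ of level $\nu$ are disjoint and lie in fixed dilates of their $P^-$. Thus
\[
\sum\lambda_R|R|\le C\rho^\nu|Z_\nu|\le Cw(Z_\nu),
\]
and \eqref{e.late} follows.
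\end{proof}

\begin{remark}
In \eqref{e.test} take $\Theta=C\log\log(e^e+t)$, and apply Lemma \ref{l.JN} with $s=0$. This gives $\Gamma_T(t)\le C\log\log(e^e+t)$ for every $T$. So Theorem \ref{t.main} recovers the theorem of \cite{RR} for H\"older kernels.
\end{remark}

For operators of types (H) and (F) we do better by cutting each corona at well chosen scales. In case (H) put $K=1$. The adjoint has the same type and the same $\omega$, and from now on $m$ denotes the symbol of $U$. Let $A^{(r)}$ be the set of integers within distance $r$ of $A$.

\begin{lemma}\label{l.adm}
For $r\ge0$, the number $C\bigl(\omega(A^{(r+K+1)})+2^{-r}\bigr)$ is admissible for $A$.
\end{lemma}

\begin{proof}
Consider case (F). Let $\{\psi_j\}$ be a smooth dyadic partition of unity, with $\psi_j$ supported in $2^{j-1}\le|\xi|\le2^{j+1}$. Let $z$ be a value of $m$ at a scale in $A$. Write
\[
m=z+(m-z)\sum_{j\in A^{(r)}}\psi_j+(m-z)\sum_{j\notin A^{(r)}}\psi_j.
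\]
The constant $z$ contributes nothing off the support. By \eqref{e.reg}, the second term satisfies Mikhlin's conditions up to order $d+2$ with constant $C\omega(A^{(r+K+1)})$, so (F4) applies to it.

The kernel of $(m-z)\psi_j$ is at most $C2^{jd}(1+2^j|x|)^{-d-1}$. Let $j(P),j(Q)\in A$. For $x\in Q$ and $y\in3P\setminus3Q$, the kernel of the third term at $x-y$ is therefore at most
\[
C2^{-r}\bigl(\ell(P)^{-d}+\ell(Q)|x-y|^{-d-1}\bigr).
\]
Its contribution on $Q$ is at most $C2^{-r}\inf_QM(f1_{3P})$, and we use the weak type of $M$.

In case (H), split the symbol in the same way with sharp cutoffs. In the third term only the scales $j<j(P)-r$ act on $Q$. They contribute at most $C2^{-r}\av{|f|}_P$.
\end{proof}

\begin{proposition}\label{p.upper}
If $T$ is of type {\rm(H)} or {\rm(F)}, then $\Gamma(t)\le C(1+\gamma_{L(t)})$.
\end{proposition}

\begin{proof}
Let $L=L(t)$, and let $w\le t$ be as in \eqref{e.test}. Choose sets $\cC_i$ that attain $\gamma_L$ to within $1$. Let $\cC_i^*$ consist of the integers within distance $2i+K+2$ of $\cC_0\cup\dots\cup\cC_i$. These sets increase with $i$, and $\#\cC_i^*\le C2^{2^{i+2}}$.

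Fix a stopping cube $R$, of scale $j$. Let $e_i$ be the least element of $\cC_i^*$ that is at least $j$, or $\infty$ if there is none. Put $e_{L+1}=j$ and $e_{-1}=\infty$, so that $e_{L+1}\le e_L\le\dots\le e_{-1}$. By the triangle inequality,
\[
F_R\le\sum_{i=-1}^L\ \sum_{P\in\cD(R):\ j(P)=e_{i+1}}F_{P,e_i}.
\]
The terms with $e_i=e_{i+1}$ vanish. In the others, Lemma \ref{l.adm} with $r=2i$ shows that
\[
\delta_i=C\bigl(\omega(A_i(j))+4^{-i}\bigr)
\]
is admissible for $[e_{i+1},e_i]$ when $i\ge0$. For $i=-1$ we take a constant $\delta_{-1}$. For a large constant $D$, Lemma \ref{l.JN} gives
\[
\int\bigl(F_{P,e_i}-(1+D2^i)\delta_i\lambda_R\bigr)_+\le C\exp(-cD2^i)\,w(3P).
\]
The thresholds add up to at most $\Theta\lambda_R$, where $\Theta=CD(1+\gamma_L)$.

Now sum over $R$ and $P$. For $i<L$, the scale of $P$ belongs to $\cC^*_{i+1}$, and each cube lies in at most two coronas. So $\sum w(3P)\le C\,\#\cC^*_{i+1}\int w$. For $i=L$ we have $P=R$, and there are at most $4+2^{2^L}$ levels. So $\sum w(3P)\le C2^{2^L}\int w$ by \eqref{e.pack}. If $D$ is large, the total is at most $C\int w$, and \eqref{e.test} finishes the proof.
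\end{proof}

\section{The inductive construction}\label{s.constr}

In this section $T$ is of type (H) or (F), and $L\ge0$ is fixed. Here $M$ is the maximal operator over all cubes, which dominates the dyadic one. With a large integer constant $C_6$, put
\[
k_i=C_62^i,\qquad n_i=2\cdot8^{2^i},\qquad N_i=n_i\bigl(1+2^i(4k_i+1)\bigr).
\]

\begin{definition}
Let $\tau_{L+1}\equiv0$. For $i=L,\dots,0$ and an interval $A\subseteq\Z$, let
\[
\tau_i(A)=\sup\Bigl(2^i\min_r\omega(B_r)+\min_r\tau_{i+1}(B_r)\Bigr).
\]
The supremum is over families of $N_i$ disjoint, finite, nonempty intervals $B_r\subseteq A$. If there is no such family, $\tau_i(A)=0$.
\end{definition}

Both $\tau_i(A)$ and $\omega(A)$ are the suprema of their values on finite subintervals of $A$.

\begin{lemma}\label{l.part}
We have $\gamma_L\le C(1+\tau_0(\Z))$.
\end{lemma}

\begin{proof}
A family of finite intervals of integers with no $N$ disjoint members can be pierced by fewer than $N$ points. One repeatedly picks the smallest right endpoint and discards the intervals that contain it.

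We build sets $\emptyset=\cC'_{-1}\subseteq\cC'_0\subseteq\dots\subseteq\cC'_L$. Let $A$ be a component of $\Z\setminus\cC'_{i-1}$, and let $\delta\in4^{-i}\Z\cap[0,2]$. Consider the finite nonempty intervals $B\subseteq A$ with
\[
\omega(B)\ge\delta,\qquad2^i\delta+\tau_{i+1}(B)>\tau_i(A).
\]
By the definition of $\tau_i$, no $N_i$ of them are disjoint. Pierce them, for every $A$ and $\delta$, and add the piercing points to $\cC'_{i-1}$ to form $\cC'_i$.

Every component $B\subseteq A$ of $\Z\setminus\cC'_i$ then satisfies
\[
2^i\omega(B)+\tau_{i+1}(B)\le\tau_i(A)+2^{-i}.
\]
Telescoping gives $\sum_{i\le L}2^i\omega(A'_i(j))\le\tau_0(\Z)+2$ for every $j$, where $A_i'(j)$ is defined from $\cC_i'$.

Also $\#\cC'_i+1\le\prod_{r\le i}(1+3\cdot4^rN_r)\le2^{2^{i+i_0}}$ for a constant $i_0$. Take $\cC_{i+i_0}=\cC'_i$, and $\cC_i=\emptyset$ for $i<i_0$. This shows that $\gamma_L\le\gamma_{L+i_0}\le C(1+\tau_0(\Z))$.
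\end{proof}

The following lemma describes one step of the construction. Its proof is given in Section \ref{s.move}.

\begin{lemma}[Move Lemma]\label{l.move}
Let $B=[j_1,j_2]$, let $k$ be a sufficiently large integer, and put $\eta=C2^{-k/4}$. Let $P$ be a dyadic cube of scale $j_1-2k$. Call its dyadic subcubes of scale $j_1-k$ \emph{cells}, and those of scale $j_2+2k$ \emph{end cubes}. Let $D_P$ be the union of the cells touching $\partial P$.

Then there are a union of end cubes $S_P\subseteq P\setminus D_P$, and functions $g_P,\tilde g_P$ supported in $P$ and constant on end cubes, such that:
\begin{enumerate}
\item $g_P$ has values in $\{-1,0,1\}$, has mean zero on each cell, and vanishes on $S_P\cup D_P$;
\item $|S_P|\ge|P|/8$ and $|D_P|\le\eta|P|$;
\item $\|Ug_P-\tilde g_P\|_1\le\eta|P|$;
\item the average of $\tilde g_P$ over $S_P$ is at least $c\,\omega(B)-\eta$.
\end{enumerate}
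For different $P$ these objects are translates of one another.
\end{lemma}

We call the pair $(B,k)$ a \emph{move}, and $[j_1-2k,j_2+2k]$ its \emph{window}.

\begin{proposition}\label{p.lower}
Let $A$ be a finite interval and $\tau=\tau_0(A)$. There is a weight $w$, supported in a dyadic cube $Q_0$ and with $\av w_{Q_0}=1$, such that
\[
w\le2^{2^{2^{L+4}}},\qquad Mw\le Cw\ \text{ on }\{w>0\},\qquad\int_{\{w>0\}}|Uw|\ge(c\tau-C)|Q_0|.
\]
\end{proposition}

\begin{proof}
\emph{The plan.} A plan is a finite list of moves with disjoint, increasing windows, together with a rule. The rule says what follows the success or the failure of each move: a later move, a win, or a loss. We define the plan of rank $i$ in a finite interval $A$ by downward induction on $i$.

If $i=L+1$, or if $\#A<N_i$, the plan is empty and is won at once. Otherwise take intervals $B_1<\dots<B_{N_i}$ that attain $\tau_i(A)$, and divide them into $n_i$ consecutive groups of equal size. Each group defines a \emph{round}. Its first interval carries the plan of rank $i+1$. Its other intervals form $2^i$ strings of length $4k_i+1$, and the middle interval $B$ of each string gives the move $(B,k_i)$. The window of this move lies in the hull of its string.

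In a round we first play the subplan and then the $2^i$ moves. If the subplan is won and all these moves succeed, the plan is won. If the subplan is lost or a move fails, we pass at once to the next round, or lose if there is none.

The following properties hold by induction.
\begin{enumerate}
\item[(i)] If each move succeeds with conditional probability at least $1/8$, the plan is won with probability at least $1/2$. Indeed, each round is won with conditional probability at least $\frac128^{-2^i}=1/n_i$.
\item[(ii)] The unbroken string of successes that ends in a win satisfies $\sum\omega(B)\ge\tau_i(A)$.
\end{enumerate}
We use the plan of rank $0$, which we may assume is not empty. It has at most $2^in_0\cdots n_i\le2^{9\cdot2^i}$ moves with parameter $k_i$. For large $C_6$, the numbers $\eta$ of all its moves therefore add up to at most $1/4$.

\smallskip
\emph{The weight.} Let $Q_0$ be a dyadic cube whose scale precedes all the windows. Start with $w=1_{Q_0}$ and $\tilde w=0$. An \emph{active} cube carries a constant density $\lambda>0$, a sign $\theta$ and a current move. Initially $Q_0$ is active, with $\theta=1$ and the first move.

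Divide an active cube into the cubes $P$ of its move. On each $P$, replace the density $\lambda$ by $\lambda(1+\theta g_P)$, and add $\lambda\theta\tilde g_P$ to $\tilde w$. Then treat the end cubes as follows.
\begin{itemize}
\item An end cube in $S_P$ counts as a success and keeps the sign $\theta$.
\item An end cube in $D_P$, or one whose density is now zero, is frozen.
\item Any other end cube counts as a failure. Its new sign is the sign of the current value of $\tilde w$, which is constant on it. If this value is zero, the sign is $1$.
\end{itemize}
After a success or a failure, the cube becomes active with the move that the plan prescribes. If the plan is won or lost, the cube is frozen. The process is finite, and $w,\tilde w$ now denote the final functions.

Each move preserves the mass of each cell and multiplies densities by $0$, $1$ or $2$. There are at most $2^{2^{L+4}}$ moves, which gives the upper bound for $w$. By (3) and the $L^2$ bound for $U1_{Q_0}$,
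\begin{equation}\label{e.err}
\int_{Q_0}|Uw-\tilde w|\le2|Q_0|.
\end{equation}

\smallskip
\emph{The gain.} Let $F$ be the set on which the plan is won. Under the probability $w\,dx/|Q_0|$, each move succeeds with conditional probability $|S_P|/|P|\ge1/8$. The probability of ever entering a set $D_P$ is at most $1/4$. By (i), $w(F)\ge|Q_0|/4$.

Let $Q$ be either $Q_0$ or an active cube created by a failure, with density $\lambda$ and sign $\theta$. Let $F_Q\subseteq Q$ be the set where all later moves succeed and the plan is won. The sets $F_Q$ partition $F$, and $w=\lambda$ on $F_Q$.

For each move in this string of successes, $F_Q$ fills the same proportion of every end cube in the corresponding sets $S_P$. So the average over $F_Q$ of the term that this move adds to $\theta\tilde w$ is at least $\lambda(c\,\omega(B)-\eta)$, by (4). The earlier terms of $\theta\tilde w$ have a nonnegative sum on $Q$, by the choice of $\theta$. Hence (ii) gives
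\[
\int_{F_Q}|\tilde w|\ge(c\tau-1)\,w(F_Q).
\]
Summing over $Q$ and using \eqref{e.err} proves the lower bound.

\smallskip
\emph{The maximal function.} Let $w(x)>0$, and let $I\ni x$ be any cube. Let $P$ be the smallest cube containing $I$ on which a move was made, and let $\lambda$ be its density before that move. Then $\lambda\le w(x)$. If there is no such cube, take $P=\R^d$ and $\lambda=1$.

The set $P\cap Q_0$ splits into frozen cubes and cubes $P'$ of subsequent moves. All of them have density at most $2\lambda$, and no $P'$ contains $I$. If $I$ is no larger than the cells of $P'$, then $I\cap P'\subseteq D_{P'}$, where the density never changes again. Otherwise the cells of $P'$ that meet $I$ lie in $3I$, and each keeps its mass. In both cases $w(I\cap P')\le2\lambda|3I\cap P'|$. Thus $w(I)\le2\lambda|3I|$, and $Mw(x)\le2\cdot3^dw(x)$.
\end{proof}

\section{Proof of the Main Theorems}\label{s.proof}

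\begin{proof}[Proof of Theorem \ref{t.main}]
Clearly (c) implies (b).

\smallskip
\emph{Each of {\rm(a)} and {\rm(b)} implies {\rm(d)}.} Here constants may depend on the constant in the hypothesis. Let $w\le t$ be supported in $Q$ with $\av w_Q=1$. We normalize Lebesgue measure so that $|Q|=1$. Put $\varphi=\Phi(t^2)/t^2\ge1$.

If $0\le v\le w$, then $a=\varphi\max(\av v_P,1/t)$ satisfies $v/a\le t^2$. By convexity $\av{\Phi(v/a)}_P\le1$. Hence
\begin{equation}\label{e.MPhi}
M_\Phi v\le\varphi\,(Mv+1/t).
\end{equation}
Let $f=\sgn(Uw)\,w/Mw$. Then $|f|\le1_Q$ and
\[
\int|Uw|\frac w{Mw}=\int(Tf)\,w.
\]
Since $Mw\ge1$ on $Q$, \eqref{e.MPhi} gives $|f|M_\Phi w\le2\varphi w$. So (b) and H\"older's inequality bound the last integral by $C\varphi$.

Now assume (a). Apply it to the weight $v=w1_E$, where $E=\{|Tf|>\lambda\}$. As in \cite{CP}, $Mv/Mw$ is at most a constant times the centered maximal function of $1_E$ for the measure $w\,dx$. That operator is bounded on $L^2(w)$. With \eqref{e.MPhi} we get $\lambda w(E)\le C\varphi\,(w(E)^{1/2}+1/t)$, and therefore
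\[
w(E)\le\frac{C\varphi^2}{\lambda^2}+\frac{C\varphi}{\lambda t}.
\]
Also $w(E)\le1$ and $w(E)\le t|E|\le t/\lambda^2$. Use the first of these for $\lambda\le\varphi$, the second for $\lambda\ge t$, and the displayed bound in between. This gives $\int|Tf|\,w\le C\varphi$.

In both cases $\Gamma(t)\le C\Phi(t^2)/t^2$, and (d) follows from Lemma \ref{l.mod}.

\smallskip
\emph{{\rm(d)} implies {\rm(a)}.} Suppose $\av{\Phi(w/a)}_Q\le1$. Then $\av w_Q\le a$, and (d) gives $\av{w\Gamma(w/a)}_Q\le Ca$. Thus $M_Tw\le CM_\Phi w$, and it suffices to prove \eqref{e.W} and \eqref{e.S} with $M_T$.

By monotone convergence we may take $w$ bounded with compact support. By homogeneity we may take $\lambda=1$. Let $f=g+b$ be the Calder\'on--Zygmund decomposition at a small height $\epsilon$, with cubes $Q_i$. Put $\Omega=\bigcup3Q_i$. By (F2) and the choice of the cubes,
\[
w(\Omega)+\int_{\Omega^c}|Tb|\,w\le C_\epsilon\int|f|\,Mw.
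\]
Let $E=\{|Tg|>1/2\}\setminus\Omega$ and $u=w1_E\sgn Tg$. By Proposition \ref{p.K},
\[
\tfrac12w(E)\le\int g\,Uu\le C\int|g|\,M_Tu+C\epsilon\,w(E).
\]
Since $u$ vanishes on $3Q_i$, we have $\sup_{Q_i}M_Tu\le C\inf_{Q_i}M_Tu$. So $\int|g|M_Tu\le C\int|f|M_Tw$. Taking $\epsilon$ small proves \eqref{e.W}.

\smallskip
\emph{{\rm(d)} implies {\rm(c)}.} Again let $w$ be bounded with compact support. We first prove the dual weak type estimate
\begin{equation}\label{e.dual}
w(\{|Uf|>CM_Tw\})\le C\|f\|_1
\end{equation}
for bounded, compactly supported $f$. We may assume $\|f\|_1\le3^{-d}\int w$, since otherwise there is nothing to prove.

Then there are maximal dyadic cubes $Q_i$ with $\av{|f|}_{Q_i}>\bar w(Q_i)$. Let $g$ be obtained by averaging $f$ on them, and let $b=f-g$ and $\Omega=\bigcup3Q_i$. We have
\[
w(\Omega)\le3^d\|f\|_1,\qquad\int_{\Omega^c}|Ub|\le C\|f\|_1,
\]
and $\av{|g|}_Q\le2^d\bar w(Q)$ for all dyadic $Q$.

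We claim that $M_Tg\le CM_Tw$. Fix a dyadic cube $Q$ and let $s\ge2^d\bar w(Q)$. Up to a null set, $Q\cap\{|g|>s\}$ is covered by the maximal dyadic $P\subsetneq Q$ with $\av w_{3P}>2^{-d}s$. On these, $\av{|g|}_P\le Cs$. Hence
\[
\int_{Q\cap\{|g|>s\}}|g|\le Cs\,|\{M(w1_{3Q})>2^{-d}s\}|\le C\int_{3Q\cap\{w>2^{-d-1}s\}}w.
\]
Put $a=2^d\sup_{P\supseteq3Q}\|w\|_P$. Apply the last estimate with $s=2^ia$, $i\ge0$, and use
\[
\Gamma(y)\le\Gamma(1)+\sum_{i\ge0}\bigl(\Gamma(2^{i+1})-\Gamma(2^i)\bigr)1_{\{y>2^i\}}\le\Gamma(2y).
\]
Since $\Gamma$ is doubling, we obtain $\av{|g|\Gamma(|g|/a)}_Q\le Ca$. So $\|g\|_Q\le C\inf_{3Q}M_Tw$. Covering an arbitrary cube by dyadic ones proves the claim.

Now \eqref{e.dual} follows from Chebyshev's inequality, the bound $w\le M_Tw$, and Proposition \ref{p.K} applied to $g$.

The operators $\mathcal Sh=U(hw)/M_Tw$ and $\mathcal S^*k=T(kw/M_Tw)$ are adjoint with respect to $w\,dx$. By \eqref{e.dual} and \eqref{e.W} with $M_T$, both are of weak type $(1,1)$ for this measure. We finish with the usual removal of exceptional sets, as in \cite{MTT}. For $1<p<\infty$, let $\Theta$ be the best constant in
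\[
\Bigl|\int(\mathcal Sh)\,k\,w\Bigr|\le\Theta\,w(E)^{1/p'}w(F)^{1/p},\qquad|h|\le1_E,\quad|k|\le1_F.
\]
It is finite by (F1), because $w$ is bounded and $M_Tw$ is bounded below on the support of $w$.

Suppose $w(E)\le w(F)$. Then $|\mathcal Sh|\le Cw(E)/(\epsilon w(F))$ outside a set of $w$-measure at most $\epsilon w(F)$. So the integral is at most
\[
C\epsilon^{-1}w(E)+\Theta\,\epsilon^{1/p}w(E)^{1/p'}w(F)^{1/p}.
\]
If $w(F)\le w(E)$, argue in the same way with $\mathcal S^*$. Taking $\epsilon$ small gives $\Theta\le C$. Thus $\mathcal S^*$ is of restricted weak type $(p,p)$ for all $p$. By Marcinkiewicz interpolation it is bounded on $L^p(w)$, uniformly in $w$. This is \eqref{e.S} with $M_T$.

For a general weight, apply this to $w_n=\min(w,n)1_{\{|x|<n\}}$ and $f_n=f1_{\{1/n\le w\le n\}}$. Since $Tf_n\to Tf$ in $L^2$, Fatou's lemma along a subsequence completes the proof.
\end{proof}

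\begin{proof}[Proof of Theorem \ref{t.formula}]
The upper bound is Proposition \ref{p.upper}. Proposition \ref{p.lower}, Lemma \ref{l.part} and the inequality $\Gamma\ge1$ give
\[
\Gamma\bigl(2^{2^{2^{L+4}}}\bigr)\ge c(1+\gamma_L).
\]
Taking $\cC_{L+1}=\cC_L$ shows that $\gamma_{L+1}\le3\gamma_L$, and $\gamma_0\le2$. The lower bound follows for all $t$.

Now suppose that (d) fails. By Lemma \ref{l.mod}, the ratio $t^2\Gamma(t)/\Phi(t^2)$ is unbounded. The argument for (b)$\Rightarrow$(d) then gives bounded weights $w_n$, supported in cubes $Q_n$ and of average $1$ there, whose best constants in \eqref{e.S} tend to infinity for every $p$.

Translate each $Q_n$ by multiples of its side length, which does not change these constants. We can place the cubes so far apart that they are disjoint and $M_\Phi w_{n'}\le2^{-n'}$ on $Q_n$ for all $n'\ne n$. Then $w=\sum_{n\ge1}w_n$ satisfies $w=w_n$ and $M_\Phi w\le2M_\Phi w_n$ on $Q_n$. This is the required weight.
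\end{proof}

\begin{proof}[Proof of Corollary \ref{c.ex}]
The Fourier multiplier satisfies \eqref{e.reg}. Indeed, $|\xi^rm^{(r)}(\xi)|\le C|m(\xi)|$ for $r\le3$, and $m$ is odd. In both cases
\[
\omega(A)\le C\max_{j\in A}\log^{-\alpha}(e+|j|),
\]
and the reverse inequality holds if $\#A\ge2$.

Any set of $2^{2^L}$ points misses two consecutive integers in $[0,4\cdot2^{2^L}]$. So $\gamma_L\ge c2^{(1-\alpha)L}$.

For the upper bound take $\cC_i=\emptyset$ for $i<3$, and for $i\ge3$ take
\[
\cC_i=\{|j|\le2^{2^{i-2}}\}\cup\{\pm2^{2^r}:0\le r\le2i\}.
\]
Then $\omega(A_i(j))\le C2^{-\alpha i}$, which gives $\gamma_L\le C2^{(1-\alpha)L}$ for $\alpha<1$.

Let $\alpha\ge1$ and $2^{2^r}\le|j|<2^{2^{r+1}}$. Among the indices $i\ge3$, only those with $i\le r+2$ contribute, and for them $\omega(A_i(j))\le C(2^{-r}+4^{-i})$. Hence $\gamma_L\le C$. Finally, $2^{L(t)}\approx\log\log(e^e+t)$.
\end{proof}

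\section{Proof of the move lemma}\label{s.move}

Put $\sigma=j_1-k$ and $\sigma'=j_2+k$. We work first on the torus $\R^d/2^{-\sigma}\Z^d$, with normalized measure and inner product. The operator $U$ acts on functions of mean zero on the torus, with norm at most $1$ on $L^2$. In case (H) it acts cell by cell, and in case (F) it acts on Fourier series. We let it annihilate constants.

Let $V$ be the space of functions on the torus that are constant on the dyadic cubes of scale $\sigma'$. There are at least $4^k$ of these cubes. Let $\tilde U=\E_{\sigma'}U$ on $V$. By symmetry, all diagonal entries of $\tilde U$ equal the same number $z$, and $|z|\le1$.

\smallskip
\emph{Step 1.} We find real $\phi,\psi\in V$, of mean zero and bounded by $1$, with
\begin{equation}\label{e.phi}
\langle(\tilde U-z)\phi,\psi\rangle\ge c\,\omega(B)-C2^{-k}.
\end{equation}
In case (H), choose $j\in B$ with $|m_j-z|\ge\omega(B)/2$. Let $\psi$ be a Rademacher function with $\E_{j+1}\psi=\psi$ and $\E_j\psi=0$, and let $\phi=\pm\psi$.

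In case (F), choose $\xi$ at a scale in $B$ with $|m(\xi)-z|\ge\omega(B)/3$. Moving $\xi$ to the nearest point of $2^\sigma\Z^d$ changes $m(\xi)$ by at most $C2^{-k}$. The function $\chi=\E_{\sigma'}e^{2\pi i\xi\cdot x}$ is then uniformly within $C2^{-k}$ of the exponential. Hence
\[
\langle(\tilde U-z)\chi,\chi\rangle=m(\xi)-z+O(2^{-k}).
\]
Take $\phi$ and $\psi$ among $\pm\operatorname{Re}\chi$ and $\pm\operatorname{Im}\chi$.

\smallskip
\emph{Step 2.} Independently on each cube of scale $\sigma'$, let the pair $(g,1_S)$ take the values
\[
(1,0),\quad(-1,0),\quad(0,1),\quad(0,0)
\]
with probabilities $\frac{1+\phi}4$, $\frac{1-\phi}4$, $\frac{1+\psi}4$ and $\frac{1-\psi}4$, respectively. Since $g1_S=0$, the diagonal of $\tilde U$ does not contribute to $\langle\tilde Ug,1_S\rangle$. The expected value of this pairing is therefore
\[
\tfrac18\langle(\tilde U-z)\phi,1+\psi\rangle=\tfrac18\langle(\tilde U-z)\phi,\psi\rangle.
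\]
By independence, the expected value of $\Delta=|\langle g,1\rangle|+|\langle1_S,1\rangle-\frac14|$ is at most $2\cdot2^{-k}$. By \eqref{e.phi}, some outcome satisfies
\[
\langle\tilde Ug,1_S\rangle-2^{k/2}\Delta\ge c\,\omega(B)-C2^{-k/2}.
\]
The pairing is at most $1$, so $\Delta\le C2^{-k/2}$.

Set $g$ equal to zero on a proportion at most $\Delta$ of the cubes, so that its mean becomes zero. This changes the pairing by at most $C2^{-k/4}$. For large $k$, the set $S$ has measure at least $1/5$. The average of $Ug$ over $S$ is then at least $c\,\omega(B)-C2^{-k/4}$.

\smallskip
\emph{Step 3.} Regard $g$, $S$ and $Ug$ as periodic on $\R^d$, and define
\[
g_P=g1_{P\setminus D_P},\qquad S_P=S\cap(P\setminus D_P),\qquad\tilde g_P=1_P\,\E_{\sigma'+k}Ug.
\]
Since $|D_P|\le2d\,2^{-k}|P|$, properties (1), (2) and (4) hold. In case (H), $Ug_P-\tilde g_P=-1_{D_P}Ug$, which gives (3).

Consider case (F).  For a dyadic cube $Q$ of scale $\sigma$, the function $g1_Q$ is bounded and has mean zero. Hence $\|U(g1_Q)\|_1\le C|Q|$, and
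\[
|U(g1_Q)(x)|\le C\bigl(\ell(Q)/\operatorname{dist}(x,Q)\bigr)^{d+1}\quad\text{off }3Q.
\]
Comparing Fourier coefficients shows that the periodic function $Ug$ equals $\sum_QU(g1_Q)$. Therefore
\[
\|Ug_P-1_PUg\|_1\le\sum_{Q\subseteq P\setminus D_P}\int_{P^c}|U(g1_Q)|+\sum_{Q\not\subseteq P\setminus D_P}\int_P|U(g1_Q)|.
\]
For $1\le r\le2^k$, the $r$-th layer of cubes on either side of $\partial P$ has at most $C2^{k(d-1)}$ members. Each of them contributes at most $C|Q|/r$. The remaining cubes together contribute at most $C2^{-k}|P|$. So the sum is at most $Ck2^{-k}|P|$.

Finally, $U$ commutes with translations. For $|y|\le\sqrt d\,2^{-\sigma'-k}$ we have, on the torus,
\[
\|Ug(\cdot+y)-Ug\|_2\le\|g(\cdot+y)-g\|_2\le C2^{-k/2}.
\]
It follows that $\|Ug-\E_{\sigma'+k}Ug\|_2\le C2^{-k/2}$ on the torus. Thus $\|1_PUg-\tilde g_P\|_1\le C2^{-k/2}|P|$, and (3) is proved. \qed

\end{document}
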